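# A two-player game with busy beaver entanglement requirements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a single two-player nonlocal game, with finitely many classical questions and answers, in which coming within $\varepsilon$ of the optimal success probability requires local dimension at least $\mathrm{BB}(\gamma\log(1/\varepsilon))$. Here $\mathrm{BB}$ is the busy beaver function and $\gamma>0$ is a constant, so the requirement outgrows every computable function of $1/\varepsilon$. This is optimal up to the value of $\gamma$, since dimension $\mathrm{BB}(\log(1/\varepsilon)+O(1))$ suffices in every game.

The result improves the exponential bound that Ji, Leung and Vidick obtained with three players. It also shows that the quantum value of an individual game can be an uncomputable real number.

---

In a nonlocal game, a referee questions several players who cannot communicate, and judges their answers by a public rule. Throughout, a game has finite question and answer sets, a rational question distribution and a deterministic rule. Let $\omega_d(G)$ be the best success probability with entanglement of local dimension $d$, and let $\omega^*(G)=\sup_d\omega_d(G)$ be the quantum value. The entanglement that a fixed game demands is measured by
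$$d_G(\varepsilon)=\min\{d:\ \omega_d(G)\ge\omega^*(G)-\varepsilon\}.$$

How fast can this function grow? Slofstra [1] showed that it can be unbounded. Dykema, Paulsen and Prakash [2] gave a small example, and the same is now known for the $I_{3322}$ inequality [3, 4, 5]. Slofstra and Vidick [6] proved a polynomial lower bound. Ji, Leung and Vidick [7] used embezzlement to obtain a three-player game with $d_G(\varepsilon)=2^{\Omega(\varepsilon^{-1/32})}$, and suggested that exponential growth might be the fastest possible. Two-player games with exponential bounds were then given by Slofstra [8] and by Coladangelo [9], who reached $2^{\Omega(\varepsilon^{-1/8})}$.

Undecidability results give more. The theorem $\mathrm{MIP}^*=\mathrm{RE}$ [10] yields *families* of games whose requirements have no computable bound in terms of the size of the game. For individual games, one can use the $\Pi_2$-completeness of deciding whether $\omega^*=1$ [11, 12]. It implies that for each computable $f$, some game of value $1$ has $d_G(1/k)>f(k)$ for infinitely many $k$. Otherwise "$\omega^*=1$" would be equivalent to the $\Sigma_2$ statement "$\omega_{f(k)}\ge1-1/k$ for all large $k$".

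For each of these games $d_G$ still has a computable bound, because once the value is known one can search for a good strategy. Going further requires a single game whose value is uncomputable. To our knowledge, none was known.

**Our results.** Fix an optimal universal machine, in the sense of Kolmogorov complexity. Programs are nonempty binary strings, and $\mathrm{BB}(n)$ is the largest integer printed by a halting program of at most $n$ bits.

**Theorem 1.** *There are a two-player game $G_{\rm BB}$ and a constant $\gamma>0$ such that the following hold.*

- *For all sufficiently small $\varepsilon>0$, $\ d_{G_{\rm BB}}(\varepsilon)\ge\mathrm{BB}(\gamma\log(1/\varepsilon))$.*
- *Every game $G$, with any number of players, has $d_G(\varepsilon)\le\mathrm{BB}(\log(1/\varepsilon)+O_G(1))$.*
- *The number $\omega^*(G_{\rm BB})$ is uncomputable, and in particular transcendental.*

Since $2^{\mathrm{BB}(n)}\le\mathrm{BB}(n+O(1))$, the lower bound also holds for the number of qubits, with a smaller $\gamma$.

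The game contains the halting games of all programs at once, and gives a small reward for each one that the players win. The main difficulty is to determine its value *exactly*. Failing a rigidity test with probability $\delta^2$ typically lets the players gain order $\delta$ in reward, so no finite penalty makes honest play optimal. We add a telescoping term to the reward that cancels this first-order gain.

**Related work.** Our rigidity test interleaves tilted CHSH tests along a geometric Schmidt spectrum, an idea of Coladangelo and Stark [13]. The closest construction is that of Douglas and Mghirbi [14]. They use a tree of words with geometric weights, and a finite game that checks infinitely many decidable conditions, to classify the complexity of perfect play. We need instead a test with square-root robustness, and an exact value below $1$.

Our isometry is a Poisson kernel in the sense of Popescu [15], and our automaton is a form of iterative array [16]. Writing scalars in terms of five projections goes back to [17] and was used for games in [2]. Fractional parts and telescoping sums supplied by the players also appear in [12], where they verify products. Undecidability in a fixed scenario or algebra is known for exact membership in the correlation set [18] and for the norm of $C^*(F_2\times F_2)$ [19]. In both results the correlation or algebra element varies with the input.

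**Discussion.** The game is much larger than the one in [7], and we have not tried to minimize it. Its value is not $1$, and as explained above it cannot be. The proof uses a form of $\mathrm{MIP}^*=\mathrm{RE}$. Some such input is needed: a game whose quantum and commuting-operator values agree has a computable value [20], so Theorem 1 itself implies a negative answer to Tsirelson's problem. We do not know whether $\gamma$ can be taken close to $1$.

**Organization.** Section 1 states the two known tests that we use. Section 2 gives the rigidity test, and Section 3 encodes the halting games. Section 4 defines $G_{\rm BB}$ and proves Theorem 1.

## 1 Preliminaries

### 1.1 Notation

The shared state is $\psi\in\mathcal H_A\otimes\mathcal H_B$, and $\langle A\rangle=\langle\psi|A|\psi\rangle$. Primes mark Bob's operators, and identity factors are omitted. Given $\delta\ge0$, we write $A\approx B$ if $\|(A-B)\psi\|=O(\delta)$. We use this only for maps of norm $O(1)$, possibly into a larger space. Implied constants may depend on the test, but never on the strategy or on $\delta$.

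A *mirror* of one player's operator $A$ is an operator $\tilde A$ of the other player with $A\approx\tilde A$. A product of boundedly many such operators is mirrored by the reversed product of their mirrors. If $N\approx0$ belongs to the same player as $A$, then $NA\approx\tilde AN\approx0$. Hence any fixed algebraic consequence of approximate relations among operators with mirrors also holds up to $\approx$. We use this without comment.

If $P$ and $Q'$ are projections of different players, then $P-Q'$ has spectrum in $\{0,\pm1\}$, so
$$|\langle P\rangle-\langle Q'\rangle|\le\|(P-Q')\psi\|^2.\tag{1}$$

A *Boolean constraint* on $p_1,\dots,p_r$ is a nonempty set $\Phi\subseteq\{0,1\}^r$ of allowed values. Its *defining polynomials* are the $p_i^2-p_i$, the commutators $[p_i,p_j]$, and, for each excluded value, the corresponding product of factors $p_i$ or $1-p_i$. Projections satisfy the constraint if these polynomials vanish.

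Call a Bell functional *simple* if it is a rational constant plus, for each pair of questions, a rational multiple of the probability of one event. After complementing events with negative coefficients and rescaling, a nonconstant simple functional becomes the success probability of a game. By Naimark dilation and truncation, a functional has the same supremum over finite-dimensional projective strategies as over all tensor-product strategies.

### 1.2 Elementary tests

Fix
$$\lambda=6/55,\qquad\mu=\sqrt\lambda,\qquad\phi\propto|00\rangle+\mu|11\rangle.$$
This choice gives $\lambda<1/8$ and makes the coefficients of the next test rational.

**Theorem 2 (Tilted CHSH test [21, 22]).** *For $\pm1$-valued observables $Z,X$ of Alice and $B_0,B_1$ of Bob, let*
$$\tau=\tfrac{244}{71}-\big\langle\tfrac{98}{71}Z+Z(B_0+B_1)+X(B_0-B_1)\big\rangle.$$

1. *We have $\tau\ge0$. Equality holds for the state $\phi$ with $Z=\sigma_z$, $X=\sigma_x$ and $B_j=\cos\nu\,\sigma_z+(-1)^j\sin\nu\,\sigma_x$, where $\tan\nu=2\mu/(1+\lambda)$.*
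2. *If $\tau\le\delta^2$, then one local isometry maps each vector $AB\psi$, for $A\in\{I,Z,X\}$ and $B\in\{I,B_0,B_1\}$, to within $O(\delta)$ of its ideal counterpart tensored with a fixed state.*

We use the following consequence, in which $X'=\operatorname{sgn}(B_0-B_1)$ and $\operatorname{sgn}0=1$:
$$XZ\approx-ZX,\qquad X\approx X'\mu^Z,\qquad X'\approx X\mu^Z.\tag{2}$$
To derive it, put $\hat X=(B_0-B_1)/(2\sin\nu)$. Linear dependencies among the nine ideal vectors give $Z\approx(B_0+B_1)/(2\cos\nu)$, and then
$$X(I-Z)\approx\mu\hat X(I+Z),\qquad\mu X(I+Z)\approx\hat X(I-Z).$$
Multiplying these on the left by $I-Z$ and $I+Z$ respectively gives the anticommutation. Applying them in succession gives $\hat X^2\approx I$. Since $|\operatorname{sgn}t-t|\le|1-t^2|$, we get $X'\approx\hat X$, and (2) follows.

The second ingredient is the strengthening of $\mathrm{MIP}^*=\mathrm{RE}$ by Natarajan and Zhang [23, Theorem 58]; see [24, Theorem 3.2] for the synchronous formulation. Their questions have constant length and their answers have polylogarithmic length. Padding gives the following weaker statement.

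**Theorem 3 (Halting games).** *There are constants $C$ and $s_0<1$ such that each program $M$ of length $n$ has a two-player game $G_M$, with questions and answers in $\{0,1\}^{Cn}$, as follows. Call $(x,y,a,b)$ forbidden if the questions $(x,y)$ have positive probability and the answers $(a,b)$ are rejected.*

1. *Given $M$, whether a tuple is forbidden can be decided in time $2^{O(n)}$.*
2. *If $M$ halts, there are projective measurements $\{A^x_a\}_a$ on one finite-dimensional space with $A^x_aA^y_b=0$ for all forbidden tuples.*
3. *If $M$ does not halt, then $\omega^*(G_M)\le s_0$.*

## 2 A two-player rigidity test

A *site* is a pair $c=(U,V)$ of binary words. Its weight is $w_c=(1-2\lambda)^2\lambda^{|U|+|V|}$, and the weights sum to $1$. Let $\mathcal F=\ell^2(\{0,1\}^*)$. For $k\in\{1,2\}$ and $b\in\{0,1\}$, let $S_{kb}$ be the isometry of $\mathcal F^{\otimes2}$ that appends $b$ to the $k$-th word. The state that we certify is
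$$\Gamma=\sum_c\sqrt{w_c}\,|c\rangle|c\rangle,\qquad\text{which satisfies}\qquad S_{kb}^\dagger\Gamma=\mu S'_{kb}\Gamma.\tag{3}$$

A *specification* consists of finitely many variables, which stand for projections, and finitely many rules of three kinds:

- Boolean constraints;
- shift rules $P^+=S_{kb}PS_{kb}^\dagger$ between two variables;
- linear rules $\sum_ja_jP_j=0$ with rational coefficients.

We always include a variable $\mathbf 1$ that is constrained to equal $I$. A *model* consists of a finite-dimensional space $\mathcal K$ and projections $P=\sum_c|c\rangle\langle c|\otimes P(c)$ on $\mathcal F^{\otimes2}\otimes\mathcal K$ that satisfy all the rules.

Figure 1 turns a specification into a Bell functional $\mathsf{Pen}$. Each index $m=(k,e,b)$, with $e\in\{0,1\}$, describes a matching on the $k$-th word: it pairs $U$ with $Ub$ whenever $|U|\equiv e\pmod2$. Every matched pair is tested as a copy of $\phi$.

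---

**Figure 1: The rigidity test.**

The *sharp symbols* are the variables, signs $Z_m$, bits $Y_m$, the bits introduced in (iv), and $\theta_1,\theta_2$. There are also signs $X_m$, which are not sharp.

The value of $\theta_k$ is either $\varnothing$, reporting that the $k$-th word is empty, or some $m=(k,e,b)$, reporting that it is $Ub$ with $|U|\equiv e$. Let $\Delta_k$ and $H_m$ be the indicators of these values. Let $L_m$ indicate that $\theta_k$ reports a word of length $\equiv e$.

Alice is asked a *context*, and returns values for its symbols that obey the stated conditions. The contexts are as follows.

(i) Each sharp symbol alone, and each Boolean constraint.

(ii) For each $m=(k,e,b)$: the context $\{\theta_k,Y_m,Z_m\}$ with $Y_m=L_m+H_m$ and $Y_mZ_m=L_m-H_m$, and the context $\{Y_m,X_m\}$.

(iii) Each pair made of one of $\theta_1,X_{(1,\cdot,\cdot)}$ and one of $\theta_2,X_{(2,\cdot,\cdot)}$.

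(iv) For each shift rule $P^+=S_{kb}PS_{kb}^\dagger$ and each $m=(k,e,b)$, with new bits $F^-,F^+,F$:

- $\{\theta_k,P,F^-\}$ with $F^-=PL_m$;
- $\{\theta_k,P^+,F^+\}$ with $F^+=P^+H_m$, and with $P^+=0$ unless $\theta_k$ reports last letter $b$;
- $\{F^-,F^+,F\}$ with $F=F^-+F^+$;
- $\{F,X_m\}$.

Bob is asked a sharp symbol, a binary question $B_{m0}$ or $B_{m1}$, or an idle question.

Let $\mathsf{Pen}_0$ be the sum of the following terms. For each context and each sharp symbol in it, take the probability that the players disagree on that symbol. For each context and each $X_m$ in it, take $\tau$ evaluated on that $X_m$, the singleton $Z_m$, and $B_{m0},B_{m1}$.

For each linear rule put $A=\sum_ja_j(P_j+\mathbf 1-I)$, using singleton contexts, and define $A'$ likewise for Bob. For a sufficiently large integer $C_0$, set
$$\mathsf{Pen}=C_0\,\mathsf{Pen}_0+2\sum_A\langle AA'\rangle.$$

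---

**Theorem 4.** *For every specification the following hold.*

1. *For rational $a_j$ and $K$, the functional $\sum_ja_j\langle P_j\rangle-K\,\mathsf{Pen}$ is simple.*
2. *Every model gives a tensor-product strategy with $\mathsf{Pen}=0$ and $\langle P\rangle=\sum_cw_c\operatorname{tr}P(c)$, where $\operatorname{tr}$ is the normalized trace.*
3. *Every finite-dimensional projective strategy has $\mathsf{Pen}=\delta^2$ for some $\delta\ge0$. Moreover, there are embeddings $\mathcal H_A\subset\mathcal F^{\otimes2}\otimes\mathcal K_A$ and $\mathcal H_B\subset\mathcal F^{\otimes2}\otimes\mathcal K_B$, with $\mathcal K_A,\mathcal K_B$ finite-dimensional, under which Alice's projections satisfy all the rules up to $\approx$, and*
$$P\approx P',\qquad S_{kb}^\dagger\approx\mu S'_{kb},\qquad S_{kb}'^\dagger\approx\mu S_{kb}.\tag{4}$$
*Here the projections of the variables are extended by zero.*

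*Proof.* For item 1, note that $P+\mathbf 1-I$ is the average of the observables $2P-I$ and $2\cdot\mathbf 1-I$. Thus each pair of questions in $\mathsf{Pen}$ contributes a rational multiple of one disagreement probability, up to a constant. Alice's marginals are paired with Bob's idle question.

For item 2, the players share $\Gamma$, one auxiliary copy of $\phi$ for each $k$, and a maximally entangled state on $\mathcal K$. Alice measures the variables as in the model, and reads $\theta_k$ from the site. On matched words, $X_m$ exchanges $U$ and $Ub$, and $Z_m$ is $+1$ on $U$ and $-1$ on $Ub$. On unmatched words they act as $\sigma_x$ and $\sigma_z$ on the $k$-th auxiliary qubit. The symbols of each context then commute and obey its conditions.

Sharp symbols commute with the reduced state, so Bob matches them by measuring their transposes. Each $X_m$ sends basis vectors with $Z_m=1$ to basis vectors whose Schmidt coefficients are $\mu$ times as large. Hence $(Z_m,X_m)$ acts on a tensor factor in the state $\phi$, on which Bob plays as in Theorem 2. Finally $A=0$ for each linear rule. Thus $\mathsf{Pen}=0$.

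We prove item 3 in two steps.

*Relations.* We have $2\langle AA'\rangle\ge\|A\psi\|^2-\|(A-A')\psi\|^2$, and the last term is $O(\mathsf{Pen}_0)$. For large $C_0$ this gives
$$\mathsf{Pen}\ge\mathsf{Pen}_0+\sum_A\|A\psi\|^2\ge0.$$
In every context, Alice's projections for a sharp symbol are therefore mirrored by Bob's. By (2), every version of $X_m$ has the mirror $X'_m\mu^{Z'_m}$, where $X'_m=\operatorname{sgn}(B_{m0}-B_{m1})$. We use the singleton versions of sharp symbols, and fix one version of each $X_m$. All identities that hold within a context then hold up to $\approx$. This gives the Boolean rules and, since $\mathbf 1\approx I$, the linear rules.

Contexts (ii) and the anticommutation in (2) give $X_mL_m\approx H_mX_m$ and $X_mH_m\approx L_mX_m$. Combined with $X_m\approx X'_m\mu^{Z_m}$, these yield
$$X_mH_m\approx\mu X'_mL'_m,\qquad X'_mH'_m\approx\mu X_mL_m.$$
It follows that $N_m=(I-L_m)X_mH_m$ and $(I-H_m)X_mL_m$ are both $\approx0$, and so are their primed versions. Define
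$$T_{kb}=\sum_{e\in\{0,1\}}H_mX_mL_m,\qquad m=(k,e,b),$$
and define $T'_{kb}$ likewise. Then
$$T_{kb}^\dagger\approx\mu T'_{kb},\qquad T_{kb}'^\dagger\approx\mu T_{kb},\qquad T_{ka}^\dagger T_{kb}\approx[a=b]\,I.\tag{5}$$

By (iii), $T_{2b}$ and $T_{2b}^\dagger$ commute up to $\approx$ with $\Delta_1$ and $T_{1a}^\dagger$. By mirroring, Bob's operators satisfy these commutation relations and the last relation in (5). By (iv),
$$T_{kb}PT_{kb}^\dagger\approx\sum_eH_mX_m(PL_m+P^+H_m)X_mH_m\approx\sum_eP^+H_m\approx P^+.$$
It remains to find embeddings under which $S_{kb}\approx T_{kb}$ and $S_{kb}^\dagger\approx T_{kb}^\dagger$. We do this for Alice; Bob's case is identical.

*The embedding.* Since $\theta_k$ is a projective measurement and $X_m^2=I$, we have exactly
$$I-\Delta_k-\sum_bT_{kb}T_{kb}^\dagger=\sum_{m=(k,\cdot,\cdot)}N_m^\dagger N_m\ \ge0.\tag{6}$$
In particular $T_{kb}$, and likewise $T'_{kb}$, are contractions. By (5), any map $\Xi$ of norm $O(1)$ on Alice's space satisfies $\|\Xi T_{kb}^\dagger\psi\|\le\mu\|\Xi\psi\|+O(\delta)$. As $2\mu<1$,
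$$\|\Xi\psi\|\le\sum_b\|\Xi T_{kb}^\dagger\psi\|+O(\delta)\quad\text{implies}\quad\Xi\approx0.\tag{7}$$

Put $T_{k,\varnothing}=I$ and $T_{k,Ub}=T_{kb}T_{k,U}$, and let
$$J_k=\sum_U|U\rangle\otimes\Delta_kT_{k,U}^\dagger:\ \mathcal H_A\to\mathcal F\otimes\mathcal H_A.$$
By (6) and induction on word length, the partial sums are contractions. Hence so is $J_k$, and
$$J_k=|\varnothing\rangle\otimes\Delta_k+\sum_bS_{kb}J_kT_{kb}^\dagger.\tag{8}$$
This gives $S_{kb}^\dagger J_k=J_kT_{kb}^\dagger$. With $\Delta_kT_{kb}=0$ and (5), it also gives $S_{kb}J_k\approx J_kT_{kb}$. We now apply (7) three times.

- Let $Q_k=(I-J_k^\dagger J_k)^{1/2}$. By (6) and (8), $Q_k^2=\sum_mN_m^\dagger N_m+\sum_bT_{kb}Q_k^2T_{kb}^\dagger$. Hence $Q_k\approx0$.
- Let $N\approx0$ act on Alice's space. By (8), $\Xi=(I\otimes N)J_1$ satisfies $\Xi\approx\sum_bS_{1b}\Xi T_{1b}^\dagger$. Hence $\Xi\approx0$.
- Let $T$ be $T_{2a}$ or its adjoint. By (8) and the commutation relations, $\Xi=(I\otimes T)J_1-J_1T$ satisfies the same approximate recursion. Hence $\Xi\approx0$.

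Set $J=(I\otimes J_2)J_1$. By the last two points, the intertwining relations pass to $J$: for both $k$, we have $S_{kb}J\approx JT_{kb}$ and $S_{kb}^\dagger J\approx JT_{kb}^\dagger$. By the first two points,
$$\langle I-J^\dagger J\rangle=\|Q_1\psi\|^2+\|(I\otimes Q_2)J_1\psi\|^2=O(\delta^2).$$
Therefore $W=J\oplus\big(|\varnothing,\varnothing\rangle\otimes(I-J^\dagger J)^{1/2}\big)$ is an isometry into $\mathcal F^{\otimes2}\otimes(\mathcal H_A\oplus\mathcal H_A)$ with $W\approx J$. It is the required embedding. ∎

The relations (4) also determine the state. Let $\Pi$ be the projection onto $\Gamma\otimes\mathcal K_A\otimes\mathcal K_B$.

**Lemma 5.** *If $(S_{kb}^\dagger-\mu S'_{kb})v$ and $(S_{kb}'^\dagger-\mu S_{kb})v$ have norm $O(\delta)$ for all $k,b$, then $\|v-\Pi v\|=O(\delta)$.*

*Proof.* Fix $k$ and drop it from the notation. Let $\Delta=I-\sum_bS_bS_b^\dagger$, define $\Delta'$ likewise, and let $\Theta=\mu\sum_bS_bS'_b$, which has norm $\sqrt{2\lambda}<1$. Up to $O(\delta)$ we have $v=\Delta v+\Theta v$. Also
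$$\Delta v-\Delta\Delta'v=\sum_bS'_b\Delta S_b'^\dagger v$$
has norm $O(\delta)$, because $\Delta S_b=0$. So $v$ is within $O(\delta)$ of $(I-\Theta)^{-1}\Delta\Delta'v$, in which the $k$-th words are in the state proportional to $\sum_U\mu^{|U|}|U\rangle|U\rangle$. The projections onto these states for $k=1,2$ commute, and their product is $\Pi$. ∎

## 3 Encoding the halting games

We first rewrite each $G_M$ as a system of small Boolean constraints, with a variable by which the players may claim that $M$ halts.

An *$\eta$-solution* of such a system consists of a vector $\xi$ of norm at most $1$ in a finite-dimensional space $\mathcal K_A\otimes\mathcal K_B$, together with positive contractions $p_u$ on $\mathcal K_A$ and $p'_u$ on $\mathcal K_B$ for each variable $u$. We require $\|(p_u-p'_u)\xi\|\le\eta$, and $\|f(p)\xi\|\le\eta$ for every defining polynomial $f$.

**Lemma 6.** *There are positive integers $r,c_0$ such that each program $M$ of length $n$ has a system $\mathcal B_M$ of Boolean constraints of arity at most $r$, with a distinguished variable $p$ called its claim, as follows.*

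1. *Variables and constraints have names of $O(n)$ bits that include $M$. Given two strings $u,v$, a multitape machine decides in linear time whether $u$ names a variable of a constraint named $v$. If so, it finds the position $i$ of $u$ and the predicate $\Phi$ of $v$.*
2. *There is a Boolean solution with $p=0$. If $M$ halts, there is a solution in finite-dimensional projections with $p=I$.*
3. *If $M$ does not halt, every $\eta$-solution has $\|p\xi\|\le2^{c_0n}\eta$.*

*Proof.* For each question $x$ and each prefix $\pi$ of an answer, introduce a variable $p_{x,\pi}$. Impose $p_{x,\varnothing}=p$ and, for proper prefixes,
$$p_{x,\pi}=p_{x,\pi0}+p_{x,\pi1}.$$

For each tuple $z=(x,y,a,b)$, introduce the bits $g_1,\dots,g_N$ of the Cook–Levin tableau of a one-tape machine that decides whether $z$ is forbidden. Here $N=2^{O(n)}$, and the last bit $g_N$ is $1$ exactly when $z$ is forbidden. Constrain each $g_i$ to be the appropriate function of $O(1)$ earlier bits; in the first row this function is a constant. Place each pair $g_i,g_j$ in a constraint that allows all values. Finally, add a variable $o_z$ and the two constraints $o_z=g_Np_{x,a}$ and $o_zp_{y,b}=0$.

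A name consists of $M$, a type, and $O(1)$ strings of length $O(n)$. Finding the predicate and variables of a constraint takes length checks, copying, changing tableau coordinates by one, and a lookup in $(M,z)$. All of this takes linear time, which proves item 1.

For item 2, give the tableau bits their correct values. Then either set all other variables to $0$, or let $p_{x,\pi}$ be the sum of the $A^x_a$ over the answers $a$ that extend $\pi$.

For item 3, write $\simeq$ for equality of vectors up to $2^{O(n)}\eta$. Consider a product of $L$ factors $p_u$ or $1-p_u$ with one defining polynomial inserted. By mirroring, it maps $\xi$ to a vector of norm $O((L+1)\eta)$.

Let $\bar g_i$ be $g_i$ if the correct value of this bit is $1$, and $1-g_i$ otherwise. Put $v_i=\bar g_i\cdots\bar g_1\xi$. In
$$v_{i-1}-v_i=(1-\bar g_i)\bar g_{i-1}\cdots\bar g_1\xi,$$
we can move the inputs of $g_i$ to the front by $O(N)$ transpositions, which produces an excluded value. So $\|v_{i-1}-v_i\|=O(N^2\eta)$. Thus $v_{N-1}\simeq v_N\simeq\xi$, and so $\bar g_N\xi\simeq\xi$. For forbidden $z$, the last two constraints then give $p_{x,a}p_{y,b}\xi\simeq0$.

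Put $\zeta=p\xi$, $P_x=\sum_ap_{x,a}$ and $P'_y=\sum_bp'_{y,b}$. The identities $P_x=p$ and $p_{x,a}p=p_{x,a}$ follow from the constraints in $2^{O(n)}$ steps. Hence
$$P_x\zeta\simeq\zeta,\qquad P'_y\zeta\simeq\zeta,\qquad p_{x,a}p'_{y,b}\zeta\simeq0\quad\text{for forbidden }(x,y,a,b).$$

Let $\chi(t)=\max(1,t)^{-1/2}$, so that $|\chi(t)-1|\le|t-1|$. The positive operators $\chi(P_x)p_{x,a}\chi(P_x)$ sum to at most $I$. Complete them to a POVM, and do the same for Bob. Since $\chi(P_x)\chi(P'_y)\zeta\simeq\zeta$, the accepted answers have total weight at least $\|\zeta\|^2-2^{O(n)}\eta\|\zeta\|$ on $\zeta$. By Theorem 3, the average of this weight over the questions is at most $s_0\|\zeta\|^2$. Therefore $\|\zeta\|\le2^{O(n)}\eta$. ∎

Next we compute labels for the sites by a local rule. If the $k$-th word of $c$ is nonempty, let $c^{-k}$ be the site obtained by erasing its last letter. An *automaton* assigns to each site a state $q(c)$ from a finite set, by a recursion
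$$q(c)=\rho(\pi_1(c),\pi_2(c)).$$
Here $\pi_k(c)=\varnothing$ if the $k$-th word is empty, and $\pi_k(c)=(b,q(c^{-k}))$ if it ends in $b$.

**Lemma 7.** *Fix an integer $\kappa\ge1$ and a multitape machine that receives the $t$-th letters of $U$ and $V$ at step $t$. There is an automaton whose state at $(U,V)$ determines whether $U=V$, whether $|V|=\kappa|U|$, and the machine's control state after $\min(|U|,|V|)$ steps.*

*Proof.* Write $(i,j)$ for the pair of prefixes of lengths $i$ and $j$. By storing a window in the state, we may let the data at $(i,j)$ depend on all earlier sites within a fixed distance. The sign of $i-j$ and the equality flag are updated from $(i-1,j-1)$. The flag for $j=\kappa i$ is copied from $(i-1,j-\kappa)$. Where these sites do not exist, the values are immediate.

Represent each tape by two stacks. At $(t+h,t)$, store the entries at depth $h\ge0$ after step $t$, together with the instruction executed at that step. The instruction and the new control state are computed at $(t,t)$ from the two letters and the data at $(t-1,t-1)$. They are copied to all sites with $\min(i,j)=t$. The new entries at depth $h$ depend only on the instruction and the old entries at depths $h-1,h,h+1$, which lie in the window. ∎

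We apply Lemma 7 with $\kappa=c_0+5$ to the following machine. Encode names by a prefix-free code that doubles each bit and adds an end marker. The machine reads one name $u$ from the start of $U$ and one name $v$ from the start of $V$, ignoring all later letters.

- If $u$ is the $i$-th variable of a constraint $v$ with predicate $\Phi$, the machine enters the control state $(i,\Phi)$ and stays there. Choose $C_1\ge1$ so that, for names from $\mathcal B_M$, this happens by step $C_1|M|$.
- If $u$ is the claim of $\mathcal B_M$ and $v$ is empty, the machine visits a control state $\star$ at exactly one step $t_M$, where $C_1|M|\le t_M=O(|M|)$.
- In all other cases it enters none of these states.

We call $(i,\Phi)$ the *label* of a site with that control state. A *reward site* is one with control state $\star$ and $|V|=\kappa|U|$. Each reward site belongs to one program $M$ and has $|U|=t_M$. The reward sites of $M$ form a finite nonempty set. Its total weight $w(M)$ is a rational number computable from $M$, and $w(M)\ge2^{-C_2|M|}$ for some integer $C_2$. Set
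$$\alpha=\sum_{M\text{ halts}}w(M).$$

## 4 A busy beaver game with two players

Figure 2 defines the game, using the following conventions.

- A Boolean function of commuting variables stands for a new variable, tied to them by a Boolean constraint.
- $P^{kb}$ is a new variable with the shift rule $P^{kb}=S_{kb}PS_{kb}^\dagger$.
- $P$ is *$k$-invariant* if $P^{kb}=P\,\mathbf 1^{kb}$ for both $b$. These rules imply algebraically that $P$ commutes with $S_{kb}$ and $S_{kb}^\dagger$.
- A *dial* is an expression $h=4(P_1+P_2-P_3+P_4-P_5)-2\cdot\mathbf 1$ in five new variables. Its shift $h^{kb}$ is taken term by term.

---

**Figure 2: The game $G_{\rm BB}$.**

Take the following specification.

(a) There is a variable $\Sigma_s$ for each automaton state $s$. One Boolean constraint requires that exactly one $\Sigma_s$ equals $1$, that for each $k$ at most one $\Sigma^{kb}_{s'}$ equals $1$, and that $s=\rho(\pi_1,\pi_2)$. Here $\pi_k$ is the pair $(b,s')$ with $\Sigma^{kb}_{s'}=1$, or $\varnothing$ if there is none. Write $\Sigma_\ell$, $\Sigma_=$ and $\Sigma_{\rm rew}$ for the sums of the $\Sigma_s$ that indicate the label $\ell$, equal words, and a reward site.

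(b) A variable $D$ is $2$-invariant and commutes with the $\Sigma_s$. Variables $E_1,\dots,E_r$ are $1$-invariant, and commute with each other and with the $\Sigma_s$.

(c) For each label $\ell=(i,\Phi)$, require $D\Sigma_\ell=E_i\Sigma_\ell$ and $[E\notin\Phi]\,\Sigma_\ell=0$. Here $\Phi$ is evaluated on as many of $E_1,E_2,\dots$ as its arity requires.

(d) Let $R=D\Sigma_{\rm rew}$. There are four dials $h_{kb}$, and a dial $h_0$ whose variables are both $1$- and $2$-invariant. They obey the linear rule
$$R+\sum_{k,b}\big(\lambda h_{kb}-h_{kb}^{kb}\big)=h_0.\tag{9}$$

Let $\mathsf{Obj}$ be Alice's expectation of the left side of (9). For a sufficiently large integer $K$, the game $G_{\rm BB}$ is the one given by the simple functional $\mathsf{Obj}-K\,\mathsf{Pen}$.

---

The first word of a site selects a variable, whose value is $D$. The second selects a constraint, whose variables have the values $E_i$. Parts (a)–(c) thus test all the systems $\mathcal B_M$, and $R$ rewards the claims. Reward sites lie so deep that a false claim costs more than it earns.

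Part (d) removes the first-order gain from deviating. The dial terms have expectation zero on $\Gamma$ whatever the dials are, so changing the dials does not help. Rule (9) makes the whole objective independent of the site, so changing the amplitudes of $\Gamma$ does not help either.

### 4.1 Completeness

**Lemma 8.** *The supremum of $\mathsf{Obj}-K\,\mathsf{Pen}$ is at least $\alpha$.*

*Proof.* We first show that any finite set of rationals in $[-2,2]$ can be realized as scalar values of a dial on one space. Let $N$ be even, and let $t\in[0,1]$ satisfy $Nt\in\mathbb Z$. For $j\in\mathbb Z_N$, let $f_j$ be the fractional part of $jt$. Since $t-f_{j+1}+f_j\in\{0,1\}$, there is a diagonal projection $P_1$ on $\mathbb C^N$ with
$$tI=P_1+\sum_jf_j\big(|j-1\rangle\langle j-1|-|j\rangle\langle j|\big).$$
The terms with $j$ even form a direct sum of blocks $f\sigma_z$. Each block is the difference of the projections $\frac12(I+\sqrt{1-f^2}\,\sigma_x\pm f\sigma_z)$. The same holds for odd $j$, so $tI=P_1+P_2-P_3+P_4-P_5$.

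Now fix a finite set $\mathcal M$ of halting programs, and let $\beta=\sum_{M\in\mathcal M}w(M)$. By Lemma 6, all the systems $\mathcal B_M$ have solutions on a common finite-dimensional space, with claim $I$ for $M\in\mathcal M$ and claim $0$ otherwise.

Let $\Sigma_s(c)=[q(c)=s]$. Let $D(U,V)$ be the projection of the variable named by $U$. Let $E_i(U,V)$ be the projection of the $i$-th variable of the constraint named by $V$. Use $0$ where there is no such variable. Rules (a)–(c) hold, and $R(c)$ is the indicator of the reward sites of $\mathcal M$.

Arrange the sites in a tree, in which the parent of $c=(U,V)$ is $c^{-2}$ if $V$ is nonempty and $c^{-1}$ otherwise. Summing over $c$ and its descendants, put
$$y(c)=\sum_{\tilde c\succeq c}\frac{w_{\tilde c}}{w_c}\,\big(R(\tilde c)-\beta\big).$$
Then $|y(c)|\le(1-2\lambda)^{-2}<2$, and $y$ vanishes at the root. Since $R$ has finite support, $y$ takes finitely many values, all rational.

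On an additional tensor factor, set $h_0=\beta$. Set $h_{kb}(c)=y(\tilde c)$ if appending $b$ to the $k$-th word of $c$ gives a child $\tilde c$ of $c$, and $h_{kb}(c)=0$ otherwise. At the site $c$, the left side of (9) is
$$R(c)+\lambda\sum_{\tilde c\text{ child of }c}y(\tilde c)-y(c)=\beta.$$
We have a model, so Theorem 4 gives a strategy with $\mathsf{Pen}=0$ and $\mathsf{Obj}=\beta$. As $\mathcal M$ grows, $\beta$ tends to $\alpha$. ∎

### 4.2 Soundness

**Lemma 9.** *There is a constant $K$ such that every finite-dimensional projective strategy has $\mathsf{Obj}\le\alpha+K\,\mathsf{Pen}$.*

*Proof.* Let $\mathsf{Pen}=\delta^2$ and apply Theorem 4. By Lemma 5, $\psi_0=\Pi\psi=\Gamma\otimes\xi$ satisfies $\|\psi-\psi_0\|=O(\delta)$, and $\|\xi\|\le1$.

For an operator $A$ of Alice, put $\|A\|_c=\|A(|c\rangle\otimes\xi)\|$. Bob's site vectors are orthogonal, so
$$\|A\psi_0\|^2=\sum_cw_c\|A\|_c^2.$$
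Call a function on sites *small* if its norm in $\ell^2(w)$ is $O(\delta)$. Then $A\approx0$ exactly when $c\mapsto\|A\|_c$ is small.

The map that sends a function $f$ to $c\mapsto f(c^{-k})$, read as $0$ where $c^{-k}$ is undefined, has norm $\sqrt{2\lambda}<1/2$ on $\ell^2(w)$. Hence for bounded $f\ge0$,
$$f(c)\le f(c^{-1})+f(c^{-2})+\text{small}\quad\text{implies that $f$ is small.}\tag{10}$$

**Part (a).** Define the projections $\Lambda_{k,(b,s)}=S_{kb}\Sigma_sS_{kb}^\dagger$ and $\Lambda_{k,\varnothing}=I-\sum_bS_{kb}S_{kb}^\dagger$. For each of the finitely many pairs $(\pi_1,\pi_2)$, the rules give
$$(I-\Sigma_{\rho(\pi_1,\pi_2)})\Lambda_{1,\pi_1}\Lambda_{2,\pi_2}\approx0.$$
Let $f(c)=\|I-\Sigma_{q(c)}\|_c$. Since $\|I-\Lambda_{k,\pi_k(c)}\|_c=f(c^{-k})$, the hypothesis of (10) holds, and $f$ is small. As $\Sigma_s\Sigma_{s'}\approx0$ for $s\ne s'$, we conclude that
$$\Sigma_s\approx\sum_{c:\,q(c)=s}|c\rangle\langle c|.\tag{11}$$

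**Part (b).** Let $S_{2,V}$ append $V$ to the second word, and put
$$g(U,V)=\big\|D|U,V\rangle\xi-S_{2,V}D|U,\varnothing\rangle\xi\big\|.$$
We have $g(U,\varnothing)=0$ and $g(U,Vb)\le g(U,V)+\|[D,S_{2b}]\|_{(U,V)}$. By (10), $g$ is small.

Fix $t$ and consider words of length at most $t$. On such sites every small function is $O(\lambda^{-t}\delta)$, with a constant independent of $t$. Write $\simeq$ for equality of vectors up to this error. Let $p_U=\langle U,\varnothing|D|U,\varnothing\rangle$, a positive contraction on $\mathcal K_A$, and define $p'_U$ from $D'$ in the same way. We claim that
$$D|U,V\rangle\xi\simeq|U,V\rangle\,p_U\xi,\qquad p_U\xi\simeq p'_U\xi.\tag{12}$$

The second relation follows by taking the component of $(D-D')\psi_0$ in which both players are at $(U,\varnothing)$.

For the first, let $v=D|U,\varnothing\rangle\xi$. Invariance gives $S_{2b}^\dagger v\simeq0$, so $v$ is approximately supported on sites with empty second word. By (11) and $[D,\Sigma_=]\approx0$, the vector $S_{2,U}v\simeq D|U,U\rangle\xi$ is approximately supported on sites with equal words. Together these give $v\simeq|U,\varnothing\rangle p_U\xi$. Since $g$ is small, (12) follows.

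Exchanging the roles of the two words gives
$$E_i|U,V\rangle\xi\simeq|U,V\rangle\,e_{V,i}\,\xi,\qquad\text{where }e_{V,i}=\langle\varnothing,V|E_i|\varnothing,V\rangle.\tag{13}$$

**Part (c).** Let $M$ be a program that does not halt. Let $U$ be the first word of one of its reward sites, and take $t=t_M=|U|$. Represent each name of $\mathcal B_M$ by a word of length $t$ that begins with its code, using $U$ for the claim.

Suppose that $V$ represents a constraint with predicate $\Phi$, and that $U_1,U_2,\dots$ represent its variables. The site $(U_i,V)$ has label $(i,\Phi)$. Rule (c) and (11)–(13) therefore give
$$e_{V,i}\xi\simeq p_{U_i}\xi\simeq p'_{U_i}\xi.$$
So on the vector $|c\rangle\xi$ with $c=(U_1,V)$, the operators $E_i$ and $p_{U_i}$ have the same mirror $p'_{U_i}$. For each defining polynomial $f$ of $\Phi$, it follows that
$$|c\rangle f(p_{U_1},p_{U_2},\dots)\xi\simeq f(E_1,E_2,\dots)|c\rangle\xi\simeq0,$$
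where the last step uses rules (b), (c) and (11).

We have obtained an $O(\lambda^{-t}\delta)$-solution of $\mathcal B_M$. Since $|M|\le t$ and $\lambda^{-1}<2^4$, Lemma 6 and (12) give
$$\|D\|_{(U,\varnothing)}=O\big(2^{(c_0+4)t}\delta\big).\tag{14}$$

We can now bound $\|R\|_c$ at every site.

- Away from the reward sites, it is small by (11).
- On the reward sites of halting programs, which have total weight $\alpha$, it is at most $1$.
- On the other reward sites $(U,V)$, it is at most $\|D\|_{(U,\varnothing)}$ plus a small function, because $R\approx\Sigma_{\rm rew}D$ and $g$ is small.

The sites with $|V|=\kappa t$ have total weight at most $(2\lambda)^{\kappa t}\le4^{-\kappa t}$. With $\kappa=c_0+5$, equation (14) yields
$$\langle\psi_0|R|\psi_0\rangle=\|R\psi_0\|^2\le\alpha+O(\delta^2)\Big(1+\sum_{t\ge1}4^{(c_0+4-\kappa)t}\Big)=\alpha+O(\delta^2).\tag{15}$$

**Part (d).** It remains to pass from $\psi_0$ to $\psi$ with an error of only $O(\delta^2)$. Let
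$$\hat R=R+\sum_{k,b}\big(\lambda h_{kb}-S_{kb}h_{kb}S_{kb}^\dagger\big).$$
For each variable $P$ occurring in $h_{kb}$, both $P^{kb}$ and $S_{kb}PS_{kb}^\dagger$ are projections mirrored by Bob's projection $(P^{kb})'$. By (1), their expectations differ by $O(\delta^2)$. Thus
$$\mathsf{Obj}=\langle\psi|\hat R|\psi\rangle+O(\delta^2).\tag{16}$$

Rule (9) gives $\hat R\approx h_0$. By invariance, $h_0$ commutes up to $\approx$ with every $S_{kb}$ and $S_{kb}^\dagger$. So by (4), the vector $h_0\psi$ satisfies the hypothesis of Lemma 5, and therefore $\|(I-\Pi)\hat R\psi_0\|=O(\delta)$.

The vector $\psi-\psi_0$ lies in the range of $I-\Pi$ and has norm $O(\delta)$. Hence the cross term $\langle\psi-\psi_0|\hat R|\psi_0\rangle$ is $O(\delta^2)$, and
$$\langle\psi|\hat R|\psi\rangle=\langle\psi_0|\hat R|\psi_0\rangle+O(\delta^2).\tag{17}$$

Finally, (3) gives $S_{kb}^\dagger\psi_0=\mu S'_{kb}\psi_0$. Since $S'_{kb}$ is an isometry on Bob's side,
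$$\langle\psi_0|S_{kb}h_{kb}S_{kb}^\dagger|\psi_0\rangle=\lambda\langle\psi_0|h_{kb}|\psi_0\rangle.$$
The dial terms cancel exactly, so $\langle\psi_0|\hat R|\psi_0\rangle=\langle\psi_0|R|\psi_0\rangle$. With (15)–(17), this gives $\mathsf{Obj}\le\alpha+O(\delta^2)$. The implied constant depends only on the specification, which does not involve $K$. ∎

### 4.3 Proof of Theorem 1

Fix an integer $K$ as in Lemma 9. By Lemmas 8 and 9,
$$\omega^*(G_{\rm BB})=a+b\alpha$$
for rationals $a$ and $b>0$. Put $\alpha_d=(\omega_d(G_{\rm BB})-a)/b$, so that $\alpha_d\le\alpha$. For any game, comparisons of $\omega_d$ with rationals are decidable by Tarski's theorem.

*Lower bound.* Let $\eta_n=2^{-C_2n-1}$, and define $F(n,d)$ as follows. Enumerate halting programs until their total weight exceeds $\alpha_d-\eta_n$, and return the least positive integer above all their outputs. The enumeration always stops, because $\alpha_d\le\alpha$. So $F$ is computable.

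Suppose that $d\ge d_{G_{\rm BB}}(b\eta_n)$. Then $\alpha_d\ge\alpha-\eta_n$, so the halting programs not yet enumerated have total weight below $2^{-C_2n}$. None of them has length at most $n$, and hence $F(n,d)>\mathrm{BB}(n)$.

On the other hand, $F(n,\mathrm{BB}(n/2))$ is printed by a program of $n/2+O(\log n)$ bits, so it is at most $\mathrm{BB}(n)$ for large $n$. Therefore
$$d_{G_{\rm BB}}(b\eta_n)>\mathrm{BB}(n/2)\qquad\text{for all large }n.$$
Taking the largest $n$ with $b\eta_n\ge\varepsilon$ proves the first item, for any $\gamma<1/(2C_2)$.

*Upper bound.* Let $G$ be any game; we may assume $\omega^*(G)>0$. Let $k=\lceil\log(1/\varepsilon)\rceil$, and let $j$ be the integer with $j2^{-k}<\omega^*(G)\le(j+1)2^{-k}$. Given $j$ as a $k$-bit string, a fixed algorithm finds the least $d$ with $\omega_d(G)>j2^{-k}$. Thus $d_G(\varepsilon)\le d\le\mathrm{BB}(k+O_G(1))$.

*Uncomputability.* If $\omega^*(G_{\rm BB})$ were computable, a search over $d$ would bound $d_{G_{\rm BB}}(2^{-k})$ by a computable function of $k$. This contradicts the lower bound. Algebraic numbers are computable, so the value is transcendental. ∎
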